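\documentclass{amsart}
\usepackage{amssymb,enumerate}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\newtheorem{atheorem}{Theorem}
\renewcommand{\theatheorem}{\Alph{atheorem}}
\newtheorem{acorollary}[atheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\sgn}{\mathrm{sgn}}

\title[Periodicity for closed manifolds]{Homological periodicity for diffeomorphism groups and configuration spaces of closed manifolds}
\author{Claude}
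\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that homological stability under connected sum for manifolds with boundary always implies eventual periodicity, with finite coefficients, for closed manifolds. The isomorphisms come from zig-zags of spaces and preserve products and operations. This gives periodicity for diffeomorphism groups in even and odd dimensions, and for mapping class groups of closed surfaces with twisted coefficients. For configuration spaces we find the optimal period of the cohomology ring, and show that the integral cohomology ring stabilizes in odd dimensions. We also disprove a prediction of Kupers and Miller about FI-modules.
\end{abstract}
\maketitle

\section{Introduction}
Let $W$ be a closed connected oriented smooth $n$-manifold and let $\Diff(W)$ be its group of orientation-preserving diffeomorphisms. Write $W^{(j)}$ for the complement of the interiors of $j$ disjoint discs in $W$. If $N$ is a second such manifold and $j\geq 1$, then gluing $(S^{n-1}\times[0,1])\#N$ to the first boundary sphere defines a stabilization map
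\[t: B\Diff_\partial(W^{(j)})\to B\Diff_\partial((W\#N)^{(j)}).\]
For many $N$ this is a homology isomorphism in a range that grows with the number of summands $N$ in $W$.

For $j=0$ there is no such map, and stability can fail. For example, if $\Gamma_g$ is the mapping class group of the closed surface $\Sigma_g$, then $H_1(\Gamma_g;H_1(\Sigma_g))\cong\Z/(2g-2)$ for $g\geq2$ \cite{Mor}. The same failure occurs for the space $C_k(M)=F_k(M)/\fS_k$ of $k$ distinct unordered points in a closed manifold, as $H_1(C_k(S^2))\cong\Z/(2k-2)$ for $k\geq 2$ \cite{FV}. For configuration spaces, Nagpal \cite{Nag}, Cantero--Palmer \cite{CP} and Kupers--Miller \cite{KM} found a substitute: homology with finite coefficients is eventually periodic in $k$. Our main result says that this is a general phenomenon. Periodicity for closed manifolds follows from stability for manifolds with boundary, however the latter was proved.

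\begin{atheorem}\label{A}
For all $d\geq2$, $n\geq2$ and $i\geq0$ there is a power $q=q(d,n,i)$ of $d$ with the following property. For all closed connected oriented $n$-manifolds $W$ and $N$ there is a zig-zag
\[B\Diff(W)\xleftarrow{\ \pi\ }Y\xrightarrow{\ \kappa\ }B\Diff(W\#qN)\]
such that, on cohomology with $\Z/d$-coefficients in degrees $\leq i$:
\begin{enumerate}[(i)]
\item The map $\pi^*$ is injective and its image contains that of $\kappa^*$. Hence
\[\sigma=(\pi^*)^{-1}\kappa^*:H^{\leq i}(B\Diff(W\#qN);\Z/d)\to H^{\leq i}(B\Diff(W);\Z/d)\]
is defined, and preserves cup products and cohomology operations.
\item The map $\sigma$ is an isomorphism if the maps $t^q:B\Diff_\partial(W^{(j)})\to B\Diff_\partial((W\#qN)^{(j)})$, for $1\leq j\leq i+2$, are isomorphisms on $H^{\leq i+1}(-;\Z/d)$.
\end{enumerate}
\end{atheorem}

Here $H^{\leq i}$ denotes the ring $H^*/H^{>i}$. Note that $q$ depends on neither $W$ nor $N$. The general form of the result, Theorem \ref{general}, allows twisted coefficients and other moduli spaces. Known stability theorems now give the following.

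\begin{acorollary}\label{B}
Let $M$ be a closed connected oriented $n$-manifold. The ring $H^{\leq i}(B\Diff(M\#kN);\Z/d)$, with its cohomology operations, is eventually periodic in $k$ with period dividing $q(d,n,i)$ in the following cases.
\begin{enumerate}[(i)]
\item $N=S^a\times S^a$ with $a\geq3$, and $\pi_1(M)$ is virtually polycyclic.
\item $N=S^a\times S^b$ with $a<b<2a-2$, and $M$ is $(b-a+2)$-connected.
\end{enumerate}
Moreover, if $F$ is a polynomial functor from finitely generated free abelian groups to finite $\Z/d$-modules, then $H^i(\Gamma_g;F(H_1(\Sigma_g)))$ is eventually periodic in $g$ with period dividing $q(d,2,i)$.
\end{acorollary}

The closest earlier results are these.
\begin{itemize}
\item Galatius and Randal-Williams \cite{GRW20} compare the stable $p$-local cohomology of $B\Diff(M\#k(S^a\times S^a))$ for different $k$, for $M$ simply connected, provided the Euler characteristics have the same $p$-adic valuation. This leaves infinitely many classes of values of $k$. Their proof uses an infinite loop space model for the stable homology. Theorem \ref{A} needs no description of the stable homology, and applies equally in odd dimensions.
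\item Nagpal \cite{Nag}, Nagpal--Snowden \cite{NS}, Gu\`es \cite{Gues} and Anderson \cite{And} prove additive periodicity theorems, with explicit periods, for quotients by symmetric groups. These include configuration spaces, their Borel constructions, and spaces of disconnected submanifolds. They use FI-modules, which are not available for the sequences in Corollary \ref{B}.
\end{itemize}

Our value of $q$ is effective but very large. For configuration spaces a second argument gives optimal periods. Kupers and Miller \cite[Theorem A]{KM} showed that the groups $H_i(C_k(M);\Z/d)$ have eventual period dividing $d$, or $d/2$ if $d$ is even, and that the integral homology groups stabilize in odd dimensions. They left open whether cup products can be preserved. Himes \cite{Him} later realized these isomorphisms by chain maps. We settle the multiplicative question.

\begin{atheorem}\label{C}
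Let $M$ be a closed connected smooth $n$-manifold, not necessarily orientable, and let $2i\leq k$.
\begin{enumerate}[(i)]
\item For all $d\geq 2$, the rings $H^{\leq i}(C_k(M);\Z/d)$ and $H^{\leq i}(C_{k+d}(M);\Z/d)$ are isomorphic.
\item If $n$ is odd, the rings $H^{\leq i}(C_k(M);\Z)$ and $H^{\leq i}(C_{k+1}(M);\Z)$ are isomorphic.
\item For $p$ prime, $H^{\leq i}(C_k(M);\F_p)$ and $H^{\leq i}(C_{k+p^2}(M);\F_p)$ are isomorphic as algebras over the Steenrod algebra.
\end{enumerate}
For $M=S^2$ and $i\geq2$, the period in (i) is minimal for every $d$, and the period in (iii) is minimal for every odd $p$.
\end{atheorem}

In particular, for even $d$ the additive period $d/2$ cannot in general be made multiplicative. Multiplicative isomorphisms were known from \cite[Theorem A]{CP} when the relevant section spaces are $p$-locally equivalent. For $n$ even this is the case when the values of $2k-\chi(M)$ have equal $p$-adic valuation. For $n$ odd it is the case when $p$ is odd or the values of $k$ have equal parity.

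Kupers and Miller also suspected that the groups $H^j(\fS_k;H^i(F_k(M);\F_p))$, which approximate the cohomology of $C_k(M)$, have period $p$ \cite[Section 1]{KM}. This is false at every prime.

\begin{atheorem}\label{D}
Let $p$ be prime and let $k\geq 2p$ be a multiple of $p$. Then $H^{2p-3}(\fS_k;H^{2p-2}(F_k(S^3);\F_p))$ is $\F_p$ if $p^2$ divides $k$, and is zero otherwise.
\end{atheorem}

The idea behind Theorem \ref{A} is that although a closed manifold has no preferred place at which to form a connected sum, the space of ways to choose $d^r$ such places becomes acyclic mod $d$ as $r$ grows. To make sense of this we use the replication map of Cantero and Palmer \cite{CP}. Defining a stabilization map by a zig-zag, and testing it on punctured manifolds, follows \cite[Section 3]{KM}. The resolution by discs is the one used by Randal-Williams to close the last boundary of a surface \cite{RW16}.

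All manifolds are smooth and of dimension $n\geq2$.

\section{Replication}
Fix $d\geq2$. For an oriented $n$-manifold $U$ without boundary, let $E_m(U)$ be the space of orientation-preserving embeddings of $m$ disjoint copies of $D^n$ in $U$, and let $D_m(U)=E_m(U)/\fS_m$. Taking $1$-jets at the centres gives a weak equivalence from $D_m(U)$ to the space of configurations of $m$ points with oriented frames. In particular $D_m(U)$ is connected if $U$ is.

Choose $d$ disjoint little discs $v\mapsto y_l+sv$ in the interior of $D^n$. Precomposing each embedded disc with these defines the \emph{replication map}
\[\rho:D_m(U)\to D_{dm}(U).\]
It commutes strictly with orientation-preserving embeddings of $U$. The aim of this section is the following uniform vanishing result.

\begin{proposition}\label{acyclic}
For each $i$ there is a $c_0=c_0(d,n,i)$ such that for every connected oriented $n$-manifold $U$, every $m\geq1$ and every $\Z/d$-module $A$, the map $\rho^{c_0}:D_m(U)\to D_{d^{c_0}m}(U)$ is zero on $H^b(-;A)$ for $0<b\leq i$.
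\end{proposition}

We use the following terminology. A tower of abelian groups is \emph{$c$-null} if every composite of $c$ consecutive maps is zero. Subquotients of $c$-null towers are $c$-null, and an extension of a $c$-null tower by a $c'$-null tower is $(c+c')$-null.

\begin{lemma}\label{disc}
Let $p$ be a prime dividing $d$. For each $i$ there is a $\nu$ such that $\rho^\nu$ is zero on $H_b(D_m(\R^n);\F_p)$ for all $m$ and all $0<b\leq i$.
\end{lemma}

\begin{proof}
We may replace $D_m(\R^n)$ by the weakly equivalent subspace of embeddings $v\mapsto x+rgv$ into the unit disc, with $r>0$ and $g\in SO(n)$. These subspaces are preserved by $\rho$. Their union over $m$ is the free algebra $\mathcal D$ on $SO(n)$ over the little $n$-discs operad, and $\rho$ is an algebra endomorphism of $\mathcal D$. Put $S=S^n\wedge SO(n)_+$. The canonical algebra map $\alpha:\mathcal D\to\Omega^nS$ is injective on $\F_p$-homology. Indeed, the homology of $\mathcal D$ is a free graded commutative algebra, and that of $\Omega^nS$ is obtained from it by inverting the class of a point \cite[Part III, Section 3]{CLM}.

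Let $f:S^n\to S^n$ be the degree $d$ collapse map given by our $d$ little discs. Define $\hat\rho:S\to S$ by $\hat\rho(v,g)=(gf(g^{-1}v),g)$. Then $\alpha\rho=(\Omega^n\hat\rho)\alpha$, because both sides are algebra maps and they agree on $SO(n)$. The homeomorphism $(v,g)\mapsto(g^{-1}v,g)$ conjugates $\hat\rho$ to $f\wedge\mathrm{id}$. So $\hat\rho$ is multiplication by $d$ on reduced integral homology.

The mapping telescope $T$ of $\hat\rho$ is thus simply connected, and its reduced homology groups are $\Z[1/d]$-modules. The same then holds for its homotopy groups, and so $\Omega^n_0T$ is $\F_p$-acyclic. For $b>0$ this says that the colimit of $H_b(\Omega^n_0S;\F_p)$ under $\Omega^n\hat\rho$ is zero. This vector space is finite-dimensional, so $\Omega^n\hat\rho$ acts nilpotently on it. Since $\Omega^n\hat\rho$ is an $H$-map, an iterate that vanishes on $H_b$ of the identity component vanishes on $H_b$ of every component. The injectivity of $\alpha_*$ finishes the proof.
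\end{proof}

Let $\Sym_m(U)=U^m/\fS_m$, and let $[d]:\Sym_m(U)\to\Sym_{dm}(U)$ repeat each point $d$ times.

\begin{lemma}\label{sym}
If $U$ is connected and $p$ is a prime dividing $d$, then $[d]^\nu$ is zero on $H_a(\Sym_m(U);\F_p)$ for $0<a<2^\nu$.
\end{lemma}

\begin{proof}
The homology of $\Sym_m(U)$ injects into that of the infinite symmetric product $SP(U)$ \cite{Dold}, and $[d]$ is compatible with multiplication by $d$ on this connected abelian monoid. Let $I$ be the positive degree part of the Hopf algebra $H_*(SP(U);\F_p)$. Multiplication by $d$ induces an algebra endomorphism which is $d=0$ on $I/I^2$. Its $\nu$-th iterate therefore sends $I$ into $I^{2^\nu}$, which is zero in degrees below $2^\nu$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{acyclic}]
Every $\Z/d$-module has a filtration of length at most $\log_2d$ whose quotients are vector spaces over fields $\F_p$ with $p\mid d$. So it suffices to prove the corresponding statement for homology with $\F_p$-coefficients.

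Let $\mathcal O$ be the poset of open subsets of $U$ diffeomorphic to a finite disjoint union of copies of $\R^n$. The members of $\mathcal O$ containing a given finite set form a cofiltered, hence contractible, poset. By the Seifert--van Kampen theorem \cite[Theorem A.3.1]{Lur}, applied to spaces of framed configurations and to symmetric products, the maps
\[\operatorname*{hocolim}_{V\in\mathcal O}D_m(V)\to D_m(U)\qquad\text{and}\qquad\operatorname*{hocolim}_{V\in\mathcal O}\Sym_m(V)\to\Sym_m(U)\]
are weak equivalences. The first gives a spectral sequence
\[E^2_{a,b}=H_a\big(\mathcal O;\,V\mapsto H_b(D_m(V);\F_p)\big)\Rightarrow H_{a+b}(D_m(U);\F_p),\]
and $\rho$ induces a map of such spectral sequences. Choose $\nu$ as in Lemma \ref{disc}, large enough that $2^\nu>i$.

The space $D_m(V)$ is a disjoint union of products of spaces $D_{m'}(\R^n)$, and $\rho$ acts factorwise. By the K\"unneth theorem, $\rho^\nu$ is zero on $E^2_{a,b}$ for $0<b\leq i$.

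Taking centres gives a bijection $\pi_0D_m(V)\to\pi_0\Sym_m(V)$, under which $\rho$ corresponds to $[d]$. The components of $\Sym_m(V)$ are contractible. Hence $E^2_{a,0}=H_a(\Sym_m(U);\F_p)$, with $\rho$ acting as $[d]$. By Lemma \ref{sym}, $\rho^\nu$ is zero on $E^2_{a,0}$ for $0<a\leq i$.

So $\rho^\nu$ is zero on $E^\infty$ in total degrees $1,\dots,i$, for every $m$. The filtration on the abutment has at most $i+1$ steps in these degrees, so $\rho^{(i+1)\nu}$ is zero there.
\end{proof}

\section{Stabilization maps and periodicity}
In this section we prove Theorem \ref{A} and Corollary \ref{B}. The integers $d$, $n$ and $i$ are fixed.

A \emph{family} $U/B$ is a smooth fibre bundle $U\to B$ whose fibres $U_b$ are connected oriented $n$-manifolds without boundary. Write $E_m(U/B)$ and $D_m(U/B)$ for the associated bundles over $B$. Put $Y_r=D_{d^r}(U/B)$, with projection $\pi_r:Y_r\to B$. Replication gives maps $Y_0\to Y_1\to\cdots$ over $B$.

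\begin{definition}
For $j\geq0$ let $B(j)=E_{j+1}(U/B)$. Let $Y_r(j)$ be the space of triples $(b;e;x)$, where $(b;e)\in B(j)$, $(b;x)\in Y_r$, and the discs $e=(e_0,\dots,e_j)$ are disjoint from the discs $x$. Forgetting the discs $e_l$ makes $B(\bullet)$ and $Y_r(\bullet)$ semisimplicial spaces, augmented over $B$ and $Y_r$. Write $B^{[j]}$ and $Y_r^{[j]}$ for the $j$-skeleta of their realizations, which are empty for $j=-1$.
\end{definition}

The maps $\pi_r$ and $\rho$ extend to semisimplicial maps. The projection $Y_r(j)\to B(j)$ is a bundle with fibre $D_{d^r}(U_b\setminus e)$, and $U_b\setminus e$ is connected because $n\geq2$.

\begin{lemma}\label{resolution}
The augmentation $\|B(\bullet)\|\to B$ is a weak equivalence. Consequently $B^{[i+1]}\to B$ is an isomorphism on cohomology in degrees $\leq i$, with any local coefficients.
\end{lemma}

\begin{proof}
Replace each disc by its $1$-jet at the centre. This is a levelwise weak equivalence to a topological flag complex over $B$, in which two frames span an edge if they lie at distinct points of one fibre. The space of vertices is a bundle over $B$ with nonempty fibres, and any finite set of vertices in a fibre has a common neighbour. These are the hypotheses of \cite[Theorem 6.2]{GRW14}, which says that the realization is weakly equivalent to $B$.
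\end{proof}

Let $\cA$ be a local system of $\Z/d$-modules on $B$. We pull it back to every space over $B$ without changing notation.

\begin{lemma}\label{descent}
There is a $c=c(d,n,i)$ such that for every family, every $\cA$ and every $a\leq i+1$, the map $\pi_c^*:H^a(B;\cA)\to H^a(Y_c;\cA)$ is injective, and its image contains the image of
\[(\rho^c)^*:H^a(Y_{2c};\cA)\to H^a(Y_c;\cA).\]
The same holds with $B$ and $Y_r$ replaced by the pairs $(B^{[j]},B^{[l]})$ and $(Y_r^{[j]},Y_r^{[l]})$, for $-1\leq l\leq j\leq i+1$.
\end{lemma}

\begin{proof}
In each case let $H^a(\pi_r)$ denote the relative cohomology of $\pi_r$, so that there is an exact sequence
\[H^a(\pi_r)\to H^a(B)\to H^a(Y_r)\to H^{a+1}(\pi_r).\]
As $r$ varies these groups form towers, with maps induced by $\rho$. We claim that the tower $H^a(\pi_r)$ is $c$-null for $a\leq i+2$, where $c=(i+2)^2c_0(d,n,i+1)$.

For $Y_r\to B$ we use the relative Serre spectral sequence. It filters $H^a(\pi_r)$ with quotients that are subquotients of the groups
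\[H^{a-1-u}\big(B;\widetilde H^u(D_{d^r}(U_b);\cA_b)\big),\qquad 0<u\leq a-1.\]
By Proposition \ref{acyclic}, the tower is $(i+2)c_0(d,n,i+1)$-null. The same argument applies to $Y_r(j)\to B(j)$, and hence to the pairs with $l=j-1$. The remaining pairs are built from at most $i+2$ of these by long exact sequences. This proves the claim.

The map $H^a(\pi_c)\to H^a(B)$ factors through the zero map $H^a(\pi_c)\to H^a(\pi_0)$, so $\pi_c^*$ is injective. If $y\in H^a(Y_{2c})$, the image of $(\rho^c)^*y$ in $H^{a+1}(\pi_c)$ comes from $H^{a+1}(\pi_{2c})$ and so is zero. Hence $(\rho^c)^*y$ lies in the image of $\pi_c^*$.
\end{proof}

From now on let $q=d^{2c}$, so that $Y_{2c}=D_q(U/B)$.

\begin{definition}
An \emph{insertion} from a family $U/B$ to a family $U'/B'$ consists of a map $\iota:Y_{2c}\to B'$ and orientation-preserving embeddings $U_b\setminus x\hookrightarrow U'_{\iota(b;x)}$ depending continuously on $(b;x)\in Y_{2c}$.
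\end{definition}

Suppose we are given an insertion, local systems of $\Z/d$-modules $\cA$ on $B$ and $\cA'$ on $B'$, and a map $\iota^*\cA'\to\pi_{2c}^*\cA$. By Lemma \ref{descent}, for $a\leq i+1$ there is a unique homomorphism
\begin{equation}\label{sigma}
\sigma:H^a(B';\cA')\to H^a(B;\cA)\qquad\text{with}\qquad\pi_c^*\sigma=(\iota\rho^c)^*.
\end{equation}
Transporting the discs $e$ along the given embeddings extends $\iota$ to a semisimplicial map $Y_{2c}(\bullet)\to B'(\bullet)$. So \eqref{sigma} also defines $\sigma$ on each of the pairs in Lemma \ref{descent}.

Over $B(j)$ there is a preferred place to insert. Fix two disjoint little discs $h,h':D^n\to D^n$ and define
\[s:B(j)\to Y_0(j),\qquad s(b;e_0,\dots,e_j)=(b;e_0h,e_1,\dots,e_j;e_0h').\]
Then $\pi_0s$ is homotopic to the identity over $B$. Put $t_j=\iota\rho^{2c}s:B(j)\to B'(j)$.

\begin{theorem}\label{general}
Suppose that $t_j^*:H^u(B'(j);\cA')\to H^u(B(j);\cA)$ is an isomorphism whenever $j\geq0$ and $j+u\leq i+1$. Then $\sigma:H^a(B';\cA')\to H^a(B;\cA)$ is an isomorphism for $a\leq i$.
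\end{theorem}

\begin{proof}
Since $\pi_c^*$ is injective, the maps $\sigma$ commute with the augmentations and with the long exact sequences of the pairs of skeleta, in degrees $\leq i+1$. Under the isomorphism $H^a(B^{[j]},B^{[j-1]})\cong H^{a-j}(B(j))$ and its analogue for $B'$, the map $\sigma$ becomes a map $\sigma_j$ with $\pi_c^*\sigma_j=(\iota\rho^c)^*$. As $\pi_0=\pi_c\rho^c$, we get
\[\sigma_j=(\pi_0s)^*\sigma_j=s^*(\rho^c)^*\pi_c^*\sigma_j=s^*(\rho^c)^*(\iota\rho^c)^*=t_j^*.\]
So $\sigma$ is an isomorphism on $H^a(B^{[j]},B^{[j-1]})$ for $a\leq i+1$. By induction on $j\leq i+1$ and the five lemma, $\sigma:H^a(B'^{[j]})\to H^a(B^{[j]})$ is an isomorphism for $a\leq i$ and is injective for $a=i+1$. Take $j=i+1$ and apply Lemma \ref{resolution}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Let $U/B$ and $U'/B'$ be the universal bundles over $B=B\Diff(W)$ and $B'=B\Diff(W\#qN)$. Fix a disc in $N$. Over $(b;x)\in D_q(U/B)$, form the connected sum of $U_b$ with one copy of $N$ at each of the $q$ parametrized discs of $x$. This does not require an ordering of the discs. The result is a bundle with fibre $W\#qN$ which contains $U_b\setminus x$ fibrewise, and a classifying map for it is an insertion.

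Take $Y=Y_c$, $\pi=\pi_c$ and $\kappa=\iota\rho^c$. Part (i) follows from Lemma \ref{descent}. The map $\sigma$ preserves products and operations because $\pi^*$ and $\kappa^*$ do and $\pi^*$ is injective.

By isotopy extension, $\Diff(W)$ acts transitively on $E_{j+1}(W)$ with local sections. Hence $B(j)\simeq B\Diff_\partial(W^{(j+1)})$, and similarly for $B'(j)$. The map $t_j$ glues the cobordism $(D^n\setminus\operatorname{int}h(D^n))\#qN$ to the first boundary sphere. This cobordism is a composite of $q$ copies of $(S^{n-1}\times[0,1])\#N$, so $t_j$ is homotopic to $t^q$. Part (ii) now follows from Theorem \ref{general}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{B}]
Take $W=M\#kN$. We need that for each $j\geq1$ the map $t$ is an integral homology isomorphism in a range tending to infinity with $k$. In case (i) this is \cite[Theorem 1.2]{GRW18} for $M$ simply connected. In general it is \cite[Theorem C]{Fri}, together with the finiteness of the unitary stable rank of $\Z[\pi_1M]$ recorded there. In case (ii) it is \cite[Theorem 1.1]{Per}, which applies because $W^{(j)}$ is again $(b-a+2)$-connected.

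For the last statement take $W=\Sigma_g$ with $g\geq2$ and $N=\Sigma_1$. Then $B\simeq B\Gamma_g$, and $B(j)$ is a classifying space for the mapping class group $\Gamma_{g,j+1}$ of the surface with $j+1$ boundary circles. Let $H_g=H_1(\Sigma_g;\Z)$, $\cA=F(H_g)$ and $\cA'=F(H_{g+q})$. Collapsing the inserted handles gives a map $\iota^*H_{g+q}\to\pi_{2c}^*H_g$, and hence a map $\iota^*\cA'\to\pi_{2c}^*\cA$.

The functor $F'(V)=\operatorname{Hom}(F(V^*),\Z/d)$ is again polynomial. Under the intersection form, the projection $H_{g+q}\to H_g$ is dual to the inclusion. So $t_j^*$ is the Pontryagin dual of the stabilization map
\[H_u(\Gamma_{g,j+1};F'(H_g))\to H_u(\Gamma_{g+q,j+1};F'(H_{g+q})).\]
The coefficient system $F'(H_g)$ has finite degree, so this map is an isomorphism for $g$ large compared with $u$ and the degree \cite{Iv,Bol}, \cite[Section 5.6]{RWW}. Now apply Theorem \ref{general}.
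\end{proof}

\begin{remark}
Theorem \ref{general} also applies to the Borel construction $B=C_k(M)/\!\!/G$, for any group $G$ of orientation-preserving diffeomorphisms of a connected oriented manifold $M$. Here $U_b$ is the complement of the configuration and $\iota$ adds the centres of the discs. The map $t_j$ covers a self-equivalence of $E_{j+1}(M)/\!\!/G$. On fibres it is an iterated stabilization map for the configuration spaces of a punctured manifold, which is a homology isomorphism in degrees $\leq k/2$ \cite{RW13}. So for such $G$, periodicity of these Borel constructions, proved additively in \cite{And}, also holds multiplicatively.
\end{remark}

\section{Optimal periods for configuration spaces}
In this section we prove Theorem \ref{C}. Let $\mathcal S_k$ be the space of degree $k$ sections of the fibrewise one-point compactification of $TM$. The scanning map $C_k(M)\to\mathcal S_k$ is an isomorphism on integral homology in degrees $\leq k/2$ \cite{McD,RW13,CP}. It therefore suffices to compare the spaces $\mathcal S_k$, which we do in all degrees. Instead of a map $\mathcal S_k\to\mathcal S_{k+m}$, we will construct a map to an approximation of $\mathcal S_{k+m}$ that remembers only the required structure.

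We identify spaces with their singular simplicial sets. For a commutative ring $R$, let $R[X]$ be the free simplicial $R$-module on $X$. Let $RX$ and $I[X]$ be the simplicial subsets of elements whose coefficients sum to $1$ and to $0$ respectively. Write $\eta:X\to RX$ for the inclusion. If $X$ is connected, then so is $RX$, and $\pi_mRX=H_m(X;R)$ for $m\geq1$. A map $f:Y\to RX$ extends linearly to a map $R[Y]\to R[X]$, and so induces $f^\sharp:H^*(X;R)\to H^*(Y;R)$.

\begin{definition}
Let $\Phi_\cup X$ be the homotopy fibre over $0$ of the map
\[RX\to I[X]\otimes I[X],\qquad v\mapsto\Delta v-v\otimes v,\]
where $\Delta$ is induced by the diagonal of $X$. Let $\Phi_\op X$ be the homotopy equalizer of the maps $R\eta,\eta_{RX}:RX\to RRX$.
\end{definition}

The second is a variant of the first stage of the Bousfield--Kan tower \cite{BK}. Let $\Phi$ be either functor. The map $\eta$ factors naturally as $X\to\Phi X\to RX$, using constant paths. There are natural maps $\Phi X\times Z\to\Phi(X\times Z)$ compatible with this factorization, induced by $(\sum r_lx_l,z)\mapsto\sum r_l(x_l,z)$. For $X$ pointed and connected and $m\geq1$ there are natural exact sequences
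\begin{gather}
H_{m+1}(X\wedge X;R)\to\pi_m\Phi_\cup X\to H_m(X;R),\label{cupseq}\\
H_{m+1}(RX;R)\to\pi_m\Phi_\op X\to H_m(X;R).\label{opseq}
\end{gather}
For a map $f:Y\to\Phi X$ we also write $f$ for its projection to $RX$.

\begin{lemma}\label{structure}
If $f:Y\to\Phi_\cup X$, then $f^\sharp$ is a ring homomorphism. If $f:Y\to\Phi_\op X$, then $f^\sharp$ commutes with all cohomology operations with $R$-coefficients, in any number of variables.
\end{lemma}

\begin{proof}
Model Eilenberg--Mac Lane spaces by the simplicial $R$-modules of normalized cocycles. A class $x:X\to K$ has a linear extension $\bar x:RX\to K$, and $f^\sharp x=\bar xf$. In particular $f^\sharp1=1$.

In the first case, $\Delta f$ and $f\otimes f$ are homotopic as maps $Y\to R(X\times X)$. The cup product is represented by a bilinear map of simplicial modules. So the cross product $x\times y$ pulls back along these two maps to $f^\sharp(x\cup y)$ and $f^\sharp x\cup f^\sharp y$ respectively.

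In the second case, let $\theta:K\to K'$ represent an operation, where $K$ is a product of Eilenberg--Mac Lane spaces. Let $g:RRX\to K'$ be the linear extension of $\theta\bar x$. Then $g\circ\eta_{RX}=\theta\bar x$ and $g\circ R\eta=\overline{\theta x}$. These become homotopic after composing with $f$, so $\theta(f^\sharp x)=f^\sharp(\theta x)$.
\end{proof}

Let $\omega_m\in\pi_{n-1}(\Omega^n_mS^n)$ be the boundary of the generator of $\pi_nS^n$ in the evaluation fibration $\Map_m(S^n,S^n)\to S^n$, where the subscripts denote degree.

\begin{proposition}\label{glue}
Suppose that $\omega_m$ maps to zero in $\pi_{n-1}\Phi(\Omega^n_mS^n)$. Then for each $k$ there is a map $f:\mathcal S_k\to\Phi\mathcal S_{k+m}$ such that $f^\sharp$ is an isomorphism.
\end{proposition}

\begin{proof}
Trivialize $TM$ over a disc centred at a point $m_0$. Evaluation at $m_0$ is a fibre bundle $\mathcal S_k\to S^n$; call its fibre $X_k$. There is a map over $S^n$
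\[\mu:\Map_m(S^n,S^n)\times_{S^n}\mathcal S_k\to\mathcal S_{k+m},\]
defined as follows. Given a section with value $y$ at $m_0$, stretch it radially so that it is constant near $m_0$. Then insert the given map $(D^n,\partial D^n)\to(S^n,y)$ in a fixed small disc which lies in this constant region and misses $m_0$. For a fixed first argument, $\mu$ is a homotopy equivalence between the fibres over $y$. A homotopy inverse is given by inserting an inverse loop.

Write the base as a union of hemispheres $D_-\cup D_+$. Choose a section $\lambda$ of the evaluation fibration over $D_-$, and trivialize all three bundles over $D_+$. On the equator, $\lambda$ becomes a map $S^{n-1}\to\Omega^n_mS^n$ representing $\pm\omega_m$. By hypothesis, its composite with $\Omega^n_mS^n\to\Phi(\Omega^n_mS^n)$ extends to a map $g:D_+\to\Phi(\Omega^n_mS^n)$.

Over $D_-$, let $f$ be $\mu(\lambda,-)$ followed by the map to $\Phi(\mathcal S_{k+m}|_{D_-})$. Over $D_+$, let $f$ be the composite
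\[D_+\times X_k\xrightarrow{(g,\mathrm{id})}\Phi(\Omega^n_mS^n)\times D_+\times X_k\to\Phi(\Omega^n_mS^n\times D_+\times X_k)\xrightarrow{\Phi\mu}\Phi(\mathcal S_{k+m}|_{D_+}).\]
These agree over the equator. They therefore define $f$ on the union of the two singular complexes, which is weakly equivalent to $\mathcal S_k$.

The resulting map on $R$-chains respects the decomposition into hemispheres. Over $D_-$ and over the equator it is induced by a fibrewise equivalence. Over $D_+$ it is a quasi-isomorphism, because its restriction to the fibre over a point of the equator is one. The Mayer--Vietoris sequence shows that $f^\sharp$ is an isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
By Lemma \ref{structure} and Proposition \ref{glue}, it suffices to show that the appropriate $\omega_m$ dies in the appropriate $\Phi$. Under the isomorphism $\pi_{n-1}(\Omega^n_mS^n)\cong\pi_{2n-1}(S^n)$, the class $\omega_m$ corresponds to $\pm m$ times the Whitehead square of the identity \cite{Wh}. So $\omega_m$ factors through the self-map of $S^{n-1}$ of degree $m$. For $n=2$ the Whitehead square is twice a generator, so $\omega_m$ factors through the self-map of degree $2m$.

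For (i), take $R=\Z/d$ and $m=d$. If $n\geq3$ then $H_n(S^{n-1}\wedge S^{n-1};R)=0$. By \eqref{cupseq}, the group $\pi_{n-1}\Phi_\cup S^{n-1}$ is killed by $d$, and so $\omega_d$ dies. If $n=2$, let $x\in\pi_1\Phi_\cup S^1$ be the image of a generator of $\pi_1S^1$. Then $x^d$ lies in the image of $H_2(S^1\wedge S^1;R)$. A reflection of $S^1$ acts trivially on this image and sends $x^d$ to $x^{-d}$. Hence $x^{2d}=1$, and again $\omega_d$ dies.

For (ii), take $R=\Z$ and $m=1$. The inclusion $SO(n+1)\to\Map_1(S^n,S^n)$ is a map of fibrations over $S^n$, so $\omega_1$ comes from $\pi_{n-1}SO(n)$. As $n\geq3$, it factors through $Z=\Sigma\Omega_0SO(n)$. By Bott's theorem \cite{Bott}, the homology of $\Omega_0SO(n)\simeq\Omega\mathrm{Spin}(n)$ is torsion-free and concentrated in even degrees. So the reduced homology of $Z$ lies in odd degrees and that of $Z\wedge Z$ lies in even degrees. Since $n$ is odd, both $H_{n-1}(Z)$ and $H_n(Z\wedge Z)$ vanish. Thus $\pi_{n-1}\Phi_\cup Z=0$ by \eqref{cupseq}, and $\omega_1$ dies.

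For (iii), take $R=\F_p$ and $m=p^2$. By \eqref{opseq}, every element of $\pi_{n-1}\Phi_\op S^{n-1}$ has order dividing $p^2$, so $\omega_{p^2}$ dies.

It remains to prove minimality. Let $k\geq2$ and $G=\pi_1C_k(S^2)$, whose abelianization is $G^{ab}=\Z/(2k-2)$. Since this is cyclic, $[G,G]=[G,[G,G]]$. The five-term exact sequence then shows that $H^2(G^{ab};\Z/d)$ injects into $H^2(G;\Z/d)$, which in turn injects into $H^2(C_k(S^2);\Z/d)$.

The group $H^1(C_k(S^2);\Z/d)$ has $d$ elements exactly when $d\mid 2k-2$. In that case a generator of $H^1(G^{ab};\Z/d)$ squares to $k-1$ times a generator of $H^2(G^{ab};\Z/d)\cong\Z/d$ \cite[Example 3.41]{Hat}. Therefore $k\equiv1\pmod d$ if and only if $H^1(C_k(S^2);\Z/d)$ has $d$ elements and all of them square to zero. So every eventual period of the ring is a multiple of $d$. Similarly, for $p$ odd, $k\equiv1\pmod{p^2}$ if and only if $H^1(C_k(S^2);\F_p)$ is nonzero and the Bockstein vanishes on it.
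\end{proof}

\begin{remark}
A map that is an isomorphism on $\F_p$-homology in degrees $\leq 2$ is an isomorphism on $H_1(-;\Z/p^r)$ for all $r$. The example of $S^2$ therefore shows that periodicity cannot be realized by zig-zags of such maps. Some weaker notion of map, as in Theorem \ref{A} or Proposition \ref{glue}, is unavoidable.
\end{remark}

\section{The cohomology of the symmetric group with coefficients in $H^*(F_k(S^3))$}
In this section we prove Theorem \ref{D}. All coefficients are $\F_p$, and FI-modules are only evaluated on sets with at least $p$ elements. Consider the FI-modules
\[A^i_k=H^{2i}(F_k(\R^3)),\qquad K^i_k=H^{2i}(F_k(S^3)),\qquad P^i_k=H^{2i+3}(F_k(S^3),F_k(\R^3)).\]

The cohomology of $F_k(\R^3)$ lies in even degrees. The group $A^i_k$ is a direct sum indexed by the partitions of $\{1,\dots,k\}$ into $k-i$ blocks, and each summand is the tensor product of the modules $A^{m-1}_m$ over the sizes $m$ of the blocks \cite[Part III]{CLM}. The complement of $F_k(\R^3)$ in $F_k(S^3)$ consists of $k$ disjoint copies of $F_{k-1}(\R^3)$ with trivial normal bundles. So the cohomology of the pair lies in odd degrees, and $P^i_k\cong\operatorname{Ind}_{\fS_{k-1}}^{\fS_k}A^i_{k-1}$.

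The $k$ projections $F_k(S^3)\to S^3$ are homotopic, since any two of them never agree and the antipodal map is homotopic to the identity. Let $z$ be the common pullback of the generator of $H^3(S^3)$. The group structure of $S^3$ gives $F_k(S^3)\cong S^3\times F_{k-1}(\R^3)$. Hence multiplication by $z$ is an isomorphism of FI-modules $K^i_k\to H^{2i+3}(F_k(S^3))$, and $K_p^{p-1}=0$. The long exact sequence of the pair thus breaks into short exact sequences of FI-modules
\begin{equation}\label{ses}
0\to K^i\to A^i\to Q^i\to0,\qquad 0\to Q^{i+1}\to P^i\to K^i\to0.
\end{equation}
Here $Q_k:=Q^1_k$ is the kernel of the sum map $\F_p^k\to\F_p$.

\begin{lemma}\label{vanish}
For $0<i<p-1$, the modules $A^i_k$ and $P^i_k$ have no $\fS_k$-cohomology in any degree. Moreover, there is an isomorphism
\[H^*(\fS_p;A_p^{p-1})\otimes H^*(\fS_{k-p})\cong H^*(\fS_k;A_k^{p-1})\]
given by the map $A_p^{p-1}\to A_k^{p-1}$ followed by the transfer from $\fS_p\times\fS_{k-p}$.
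\end{lemma}

\begin{proof}
For $2\leq m<p$ the module $A^{m-1}_m$ has no $\fS_m$-invariants, because $C_m(\R^3)$ is rationally acyclic and $p\nmid m!$. Suppose a partition has a block of such a size $m$. Its stabilizer has a normal subgroup of order prime to $p$ with no invariants on the corresponding summand, namely the product of the symmetric groups of the blocks of size $m$. By Shapiro's lemma, the orbit of this partition contributes no cohomology.

This covers all partitions when $0<i<p-1$. When $i=p-1$ it covers all except those consisting of one block of size $p$ and singletons. Shapiro's lemma and the K\"unneth theorem give the remaining assertions.
\end{proof}

For an FI-module $V$, let $T:H^*(\fS_p;V_p)\to H^*(\fS_k;V_k)$ be the map to $H^*(\fS_p\times\fS_{k-p};V_k)$ followed by the transfer. This is part of the divided power structure of Nagpal and Snowden \cite{NS}. It is natural in $V$ and commutes with connecting homomorphisms.

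\begin{proof}[Proof of Theorem \ref{D}]
By Lemma \ref{vanish}, the connecting homomorphisms of \eqref{ses} give isomorphisms $H^j(\fS_k;Q_k)\cong H^{j+2p-4}(\fS_k;Q_k^{p-1})$ for all $j\in\Z$. So the map $A^{p-1}\to Q^{p-1}$ induces maps
\[\varphi_j:H^{j+2p-4}(\fS_k;A_k^{p-1})\to H^j(\fS_k;Q_k)\]
that commute with $T$, and there is an exact sequence
\[0\to\operatorname{coker}\varphi_0\to H^{2p-3}(\fS_k;K^{p-1}_k)\to\ker\varphi_1\to0.\]
For $k=p$, every $\varphi_j$ is an isomorphism because $K_p^{p-1}=0$.

Suppose $p\mid k$. Then $H^0(\fS_k;Q_k)$ is spanned by the sum $u_k$ of the basis vectors of $\F_p^k$. The image $\epsilon_k\in H^1(\fS_k;Q_k)$ of $1$ under the connecting map of $0\to Q_k\to\F_p^k\to\F_p\to0$ is nonzero. The class $\epsilon_p$ spans $H^1(\fS_p;Q_p)$, since $H^1(\fS_p;\F_p^p)=H^1(\fS_{p-1})=0$. Counting cosets and applying Lucas' theorem gives
\[Tu_p=\binom{k-1}{p-1}u_k=u_k,\qquad T\epsilon_p=\binom kp\epsilon_k=\frac kp\,\epsilon_k.\]
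Put $x_0=\varphi_0^{-1}u_p$ and $x_1=\varphi_1^{-1}\epsilon_p$. The first formula shows that $\varphi_0$ is surjective.

If $p$ is odd, Lemma \ref{vanish} shows that $Tx_1$ is a basis of the source of $\varphi_1$. By the second formula, $\ker\varphi_1$ is $\F_p$ if $p^2\mid k$ and is zero otherwise.

If $p=2$, a basis consists of $Tx_1$ and $\sgn\cdot Tx_0$, where $\sgn\in H^1(\fS_k)$ is the sign class. We have $\varphi_1(\sgn\cdot Tx_0)=\sgn\cdot u_k$. This class has nonzero image in $H^1(\fS_k;\F_2^k)=H^1(\fS_{k-1})$, whereas $\epsilon_k$ maps to zero there. So $\sgn\cdot u_k$ and $\epsilon_k$ are linearly independent, and the same conclusion holds.
\end{proof}

\end{document}
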